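# MINIMIZING AREA AMONG LAGRANGIAN SURFACES OF ARBITRARY TOPOLOGICAL TYPE

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper concerns lagrangian surfaces of least area in a homology class of a compact symplectic 4-manifold, when the comparison surfaces may have any topological type. Schoen and Wolfson [SW, Theorem 8.1] proved that the lagrangian homology is generated by branched lagrangian immersions with finitely many conical points of Maslov index $\pm1$. Each of their maps minimizes area among maps from one fixed surface with prescribed periods. This leaves open the possibility that the area can be lowered again and again by adding topology, so that the true minimizer is not a surface of finite type. They also proposed the study of $\mathbb Z_2$ homology.

We show that with $\mathbb Z_2$ coefficients the true minimizer is a closed surface. Suppose that the symplectic form is rational, and require the periods to be quantized in the sense described below. Then every class in $H_2(N;\mathbb Z_2)$ contains a cycle of least area, and every such cycle is a closed lagrangian surface, smoothly immersed except at finitely many conical points of Maslov index $\pm1$ (Theorem 7.1). No bound on the topology is assumed, and there are no branch points. Moreover, only finitely many of the stable cones can occur (Proposition 4.4), although Gaia, Li and Orriols [GLO] have shown that all of them minimize area among discs. Some condition on the periods is necessary. Without one, there are $\mathbb Z_2$ classes in K3 surfaces which have no minimizer of finite type (Proposition 7.3).

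The closest earlier work is that of Orriols [O], who minimized area among legendrian integral currents of any dimension and proved regularity on an open dense set. He conjectured that in dimension two the singular set is discrete and of the kind found in [SW]. Theorem 7.1 establishes this picture for $\mathbb Z_2$ coefficients in circle bundles over symplectic 4-manifolds. For integer coefficients we fall short of the conjecture. We prove it away from the closed set of points where a tangent cone contains a plane of multiplicity at least two (Theorem 7.2), and we obtain no information at those points. In a different direction, Pigati and Rivière [PR] extended the regularity theorem of [SW] to stationary maps from a given surface. For the unconstrained area, the absence of branch points mod 2 goes back to Federer [F2].

The proof reduces the problem to the mapping problem. We use the monotonicity formula of [SW], with the simpler hamiltonian introduced by Rivière [Ri] and applied to varifolds in [PR]. It shows that near a point of density one a minimizer is close to a plane at every scale. Following an idea of Reifenberg [Re], we conclude first that it is a topological disc. The ambient geometry is subriemannian, so for this we use the intrinsic theorem of Cheeger and Colding [CC]. The uniformization theorem of Rajala [Ra] then gives a conformal parametrization, to which the regularity theorem of [SW] applies. We apply that theorem twice more, to the tangent cones and to the ends at a singular point.

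The setting is as follows. Let $(N,\omega)$ be a compact connected symplectic 4-manifold with compatible metric $g$. We call $\omega$ *rational* if a positive multiple of $[\omega]$ is integral. In this case there is a *prequantization*: a principal $\mathbb R/c\mathbb Z$ bundle $\pi:M\to N$ with a connection form $\alpha$ such that $d\alpha=-2\pi^*\omega$. Dividing $M$ by the subgroup of order two, we may always arrange that its Euler class is even. We give $M$ the metric $\pi^*g+\alpha^2$.

Let $G$ be $\mathbb Z$ or $\mathbb Z_2$. A rectifiable chain with coefficients in $G$ is *horizontal* if almost all its tangent spaces lie in $\ker\alpha$. Horizontal 2-chains are called *legendrian*. A *minimizer* for $\mathfrak a\in H_2(N;G)$ is a legendrian cycle $T$ in $M$ of least mass among those with $\pi_*[T]=\mathfrak a$. A Lipschitz map $\ell:\Sigma\to N$ of a closed surface is *quantized* if it has a horizontal lift to $M$. Such a map is lagrangian. When $N$ is simply connected, a lagrangian map is quantized exactly when all its periods lie in $\frac c2\mathbb Z$. The lift of a quantized map defines a legendrian cycle whose mass is at most the area $A(\ell)$.

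## 2. Preliminaries

Let $\mathbb H=\mathbb C^2\times\mathbb R$ have coordinates $(z,\varphi)$, $z=x+iy$, and contact form $\alpha=d\varphi-\eta$, where $\eta=x\cdot dy-y\cdot dx$. With the product $(z,\varphi)(z',\varphi')=(z+z',\varphi+\varphi'+\omega(z,z'))$ this is the Heisenberg group. Left translations and unitary maps preserve $\alpha$ and the euclidean metric on $\ker\alpha$. Set
$$\rho=(|z|^4+4\varphi^2)^{1/4},\qquad B_r=\{\rho<r\}.$$
The function $\rho$ is homogeneous for the dilations $(z,\varphi)\mapsto(\lambda z,\lambda^2\varphi)$, and its horizontal gradient has length at most 1. On $\mathbb H$ and on $M$ we write $d$ for the distance defined by the lengths of horizontal curves.

For each $P\in M$ fix Darboux coordinates centered at $\pi(P)$ in which $g$ is euclidean at the origin. Choose the fibre coordinate so that $\alpha=d\varphi-\eta$ and $P=0$. We call this the *chart at $P$*. The charts may be taken contractible, of a uniform size, and with uniform bounds on all derivatives of $g$. In the chart at $P$ the functions $\rho$ and $d(P,\cdot)$ are comparable.

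If we dilate the chart at $P_k$ by $1/r_k$, where $r_k\to0$, the rescaled metrics converge smoothly to the euclidean one, and $d/r_k$ converges locally uniformly to the distance of $\mathbb H$. If $d(P_k,Q_k)=O(r_k)$, the transition maps between the rescaled charts at $P_k$ and $Q_k$ subconverge smoothly to a left translation composed with a unitary map.

We use the compactness, lower semicontinuity and slicing theorems for rectifiable chains; see [F1, §§4.2, 4.3] and [Fl]. We write $\mathbf M(T)$ for the mass and $\|T\|$ for the mass measure. A legendrian cycle $T$ is *minimizing* in an open set $U$ if $\|T\|(W)\le\|T+S\|(W)$ for every open $W\Subset U$ and every legendrian cycle $S$ supported in $W$.

**Lemma 2.1.** *A compactly supported 1-cycle $Z$ of finite mass in $\mathbb R^5$ is a countable sum of Lipschitz loops whose lengths add up to $\mathbf M(Z)$. If $Z$ is horizontal, so are the loops.*

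*Proof.* For $G=\mathbb Z$ see [F1, 4.2.25]. A cycle mod 2 is a limit of polyhedral cycles mod 2 with converging masses. Each of these is a graph with even vertices, so it can be oriented as an integral cycle. Passing to the limit, $Z$ is the reduction of an integral cycle of the same mass. Since the lengths add up, the loops are tangent to $Z$ almost everywhere. □

The next result is due to Gromov [G] and Allcock [Al]. For the Lipschitz form stated here see [Ma] and [WY].

**Proposition 2.2.** *A horizontal loop of length $L$ in $\mathbb H$, parametrized with constant speed, extends to a $CL$-Lipschitz map from the unit disc to $(\mathbb H,d)$. The constant $C$ is absolute.*

**Lemma 2.3.** *(a) A compactly supported horizontal 1-cycle $Z$ in $\mathbb H$ bounds a legendrian chain of mass at most $C\mathbf M(Z)^2$, supported within distance $C\mathbf M(Z)$ of $\operatorname{spt}Z$.*

*(b) Let $Z_k\to0$ be horizontal 1-cycles of bounded mass, supported in a fixed compact set. Along a subsequence $Z_k=\partial S_k$, where the $S_k$ are legendrian, are supported in a fixed compact set, and satisfy $\mathbf M(S_k)\to0$.*

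*Proof.* For (a), fill each loop of Lemma 2.1 by Proposition 2.2.

For (b), let $L$ bound the masses. Write $Z_k=\sum_j\gamma_{k,j}$ with lengths nonincreasing in $j$. Along a subsequence each $\gamma_{k,j}$ converges uniformly to a horizontal loop $\gamma_j$. The $j$th loop has length at most $L/j$, so the tails $\sum_{j>J}\gamma_{k,j}$ and $\sum_{j>J}\gamma_j$ bound legendrian chains of mass at most $CL^2/J$.

If $\sup d(\gamma_{k,j},\gamma_j)\le\varepsilon$, cut both loops into corresponding arcs of length at most $\varepsilon$, join corresponding endpoints by shortest horizontal curves, and fill the quadrilaterals. Thus $\gamma_{k,j}-\gamma_j$ bounds a legendrian chain of mass at most $C(L+\varepsilon)\varepsilon$. It follows that $Z_k-\sum_j\gamma_j$ bounds legendrian chains whose masses tend to zero. Since $Z_k\to0$, we have $\sum_j\gamma_j=0$. □

**Lemma 2.4.** *The form $d\alpha$ vanishes on almost every tangent plane of a legendrian cycle $T$.*

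*Proof.* For $G=\mathbb Z$ this follows from $T(f\,d\alpha)=T(d(f\alpha))-T(df\wedge\alpha)=0$.

Let $G=\mathbb Z_2$. At almost every point $P$, the chain $T$ differs from a $C^1$ surface by a chain of mass $o(r^2)$ in the euclidean ball of radius $r$ of the chart at $P$. Let $\Pi\subset\mathbb C^2\times\{0\}$ be the tangent plane. For suitable $r_k\to0$, the slices of $T$ by the euclidean spheres of radius $r_k$, multiplied by $1/r_k$, converge to the unit circle of $\Pi$, and their masses tend to $2\pi$.

Decompose these slices into loops and pass to the limit as in the preceding proof, using the euclidean isoperimetric inequality for the tails. The limit loops add up to the circle and have total length at most $2\pi$. Hence one of them runs once around the circle. Each loop of a slice is horizontal before rescaling, so it satisfies $\oint\eta=0$. This condition survives the rescaling and the limit. Therefore $d\eta$ vanishes on $\Pi$. □

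For relatively prime positive integers $p,q$, let $C_{p,q}\subset\mathbb C^2$ be the image of the conformal map
$$u_{p,q}(re^{i\vartheta})=\frac{r^{\sqrt{pq}}}{\sqrt{p+q}}\left(\sqrt q\,e^{ip\vartheta},\ i\sqrt p\,e^{-iq\vartheta}\right).$$
Its link is an embedded curve of length $2\pi\sqrt{pq}$. Its Maslov index, the winding number of the lagrangian angle, is $p-q$. The cone $C_{1,1}$ is a plane.

Let $D$ be the unit disc. A weakly lagrangian map $\ell\in W^{1,2}(D,N)$ is *locally minimizing* if, on a small disc about each point, it has least area among such maps with the same boundary values.

**Theorem 2.5.** (Schoen, Wolfson) *Let $\ell:D\to N$ be nonconstant, weakly conformal and locally minimizing. Then $\ell$ is locally Lipschitz, and it is a smooth hamiltonian stationary immersion off a discrete set. At each point there are rescalings of the domain and the target along which $\ell$ converges, locally uniformly and in $W^{1,2}_{loc}$, to a tangent map*
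$$\tau\mapsto U\,u_{p,q}(\lambda\tau^n),\qquad U\in U(2),\quad \lambda\ne0,\quad n\ge1.$$
*Either $p=q=1$, or $|p-q|=1$ and $n=1$. If $p=q=n=1$, then $\ell$ is a smooth immersion near the point.*

This combines Lemma 4.9, Theorems 4.10 and 7.1, and Propositions 7.3 and 7.5 of [SW]. The horizontal lifts of the rescaled maps also converge locally uniformly. Indeed $|\nabla\varphi|\le|z||\nabla z|$, so the energy decay in the proof of [SW, Theorem 2.8] gives them a uniform Hölder bound.

Finally we need the following results on metric spaces. Part (a) is from [CC, Appendix 1]. Part (b) combines [Ra, Theorems 1.4 and 1.6] with [Wi, Theorem 1.1].

**Theorem 2.6.** (Cheeger, Colding; Rajala; Williams) *(a) There is $\varepsilon_0>0$ with the following property. Let $P$ be a point of a complete metric space. Suppose that for all small $r$, every ball of radius $r$ centered near $P$ is within Gromov–Hausdorff distance $\varepsilon_0r$ of a euclidean disc of radius $r$. Then $P$ has a neighborhood homeomorphic to $\mathbb R^2$.*

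*(b) Let $(Y,d)$ be homeomorphic to $\mathbb R^2$, and suppose that each ball of radius $r$ has Hausdorff measure $\mathcal H^2_d$ at most $Cr^2$. Then there is a homeomorphism $h$ from a plane domain onto $Y$ with a weak upper gradient $g_h$ such that $\int_Eg_h^2\le K\,\mathcal H^2_d(h(E))$ for some constant $K$ and all Borel sets $E$.*

## 3. The First Variation of Area

From now on $T$ is a legendrian cycle in $M$ which is minimizing in every chart, and $X=\operatorname{spt}T$. Constants may depend on $M$ and $\mathbf M(T)$.

**Lemma 3.1.** *For $P\in X$ and small $r$ we have $\|T\|(B_r)\ge cr^2$ in the chart at $P$.*

*Proof.* Let $v(r)=\|T\|(B_r)>0$. For almost every $r$ the slice of $T$ by $\partial B_r$ is a horizontal cycle of mass at most $2v'(r)$. If $v'(r)$ is below a fixed constant, the filling of Lemma 2.3(a) lies in the chart, and so $v\le C(v')^2$. Otherwise this inequality holds because $v\le\mathbf M(T)$. Now integrate. □

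Put $s=\frac12|z|^2$ and $t+i\theta=\log(s+i\varphi)$, so that $e^t=\rho^2/2$ and $|\theta|\le\pi/2$. A function $h(s,\varphi)$ generates a contact vector field whose $\mathbb C^2$ component is $V_h=h_sJz-h_\varphi z$. On a horizontal plane on which $d\alpha$ vanishes, the euclidean tangential derivatives satisfy
$$\nabla s=z^\top,\qquad\nabla\varphi=(Jz)^\top,\qquad|\nabla s|^2+|\nabla\varphi|^2=2s,$$
$$\operatorname{div}V_h=\nabla h_s\cdot\nabla\varphi-\nabla h_\varphi\cdot\nabla s-2h_\varphi .$$
In the variables $t,\theta$ these become the identities of [SW, §3]:
$$|\nabla t|^2+|\nabla\theta|^2=2e^{-t}\cos\theta,$$
$$\operatorname{div}V_h=-2e^{-t}(h_{t\theta}\cos\theta+h_t\sin\theta)+2(h_{t\theta}-h_\theta)|\nabla\theta|^2+(h_{tt}-h_{\theta\theta}-2h_t)\nabla t\cdot\nabla\theta.\tag{3.1}$$
By Lemma 2.4 they hold almost everywhere on $T$. Let $\mu$ be the mass measure of $T$ for the euclidean metric of the chart at $P$. Contact flows preserve legendrian cycles, so for $h$ smooth with compact support
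$$\Big|\int\operatorname{div}V_h\,d\mu\Big|\le C\int\big(|z||\nabla V_h|+|V_h|\big)\,d\mu.\tag{3.2}$$

Fix a smooth nonincreasing function $\chi$ equal to 1 on $(-\infty,-\log4]$ and to 0 on $[0,\infty)$. Let $\chi_r=\chi(t-\log(r^2/2))$ and $\psi_r=-\partial_t\chi_r$. Then $\psi_r\ge0$ is supported in $\{r/2\le\rho\le r\}$. Define
$$\Theta(P,r)=\frac1{2\pi}\int\Big[\psi_re^{-t}(\cos\theta+\theta\sin\theta)-\psi_r|\nabla\theta|^2+\big(\psi_r-\tfrac12\partial_t\psi_r\big)\theta\,\nabla t\cdot\nabla\theta\Big]d\mu .$$
For a cone in $\{\varphi=0\}$ this is the mass of the link divided by $2\pi$. Taking $h=(\chi_a-\chi_b)\theta$ with $b<a$ in (3.1) and (3.2), we get
$$\Theta(P,a)-\Theta(P,b)=\frac1{2\pi}\int(\chi_a-\chi_b)|\nabla\theta|^2d\mu+O\Big(\int_{B_a\setminus B_{b/2}}\rho^{-1}d\mu\Big).\tag{3.3}$$
For a minimizing cycle in $\mathbb H$ we define $\Theta(Q,r)$ by left translation, and (3.3) holds with no error term.

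**Proposition 3.2.** *There is $r_0>0$ such that for $P\in X$ and $b\le a\le r_0$,*
$$\|T\|(B_a)\le Ca^2,\qquad\Theta(P,b)\le\Theta(P,a)+Ca .$$
*In particular the density $\Theta(P)=\lim_{r\to0}\Theta(P,r)$ exists.*

*Proof.* Let $n(r)=\int\psi_re^{-t}d\mu$. We have $\cos\theta+\theta\sin\theta\ge1$, $|\nabla t|^2\le2e^{-t}$, and $(\partial_t\psi_r)^2\le C\psi_r$ because $\psi_r\ge0$. The Schwarz inequality therefore gives
$$2\pi\Theta(P,r)\ge\tfrac12n(r)-C\int_{B_r\setminus B_{r/2}}|\nabla\theta|^2d\mu.\tag{3.4}$$
Also $|\Theta(P,r)|\le Cr^{-2}\mu(B_r)$. Since $\int_0^\infty\psi_b\,db/b=\frac12$ away from the origin,
$$\mu(B_r)\le2r^2\sup_{b\le2r}n(b).\tag{3.5}$$

Suppose that $K=\sup_{r\le r_0}r^{-2}\mu(B_r)$ is finite. This holds at almost every $P$, because $B_r$ lies in a Riemannian ball of radius $Cr$. The error in (3.3) is then at most $CKa$, so $\int\chi_{r_0}|\nabla\theta|^2d\mu$ is finite. By (3.4), $\liminf_{b\to0}\Theta(P,b)\ge0$. Using (3.3) again, both $\int\chi_{r_0}|\nabla\theta|^2d\mu$ and $\Theta(P,b)$ are at most $Cr_0^{-2}\mu(B_{r_0})+CKr_0$. Now (3.4) and (3.5) give
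$$K\le Cr_0^{-2}\mu(B_{r_0})+CKr_0 .$$
For a small fixed $r_0$ this bounds $K$ independently of $P$. The points considered are dense in $X$, so the mass bound holds at all points of $X$. The second inequality then follows from (3.3). □

Let $T_{P,r}$ denote $T$ in the chart at $P$, dilated by $1/r$.

**Proposition 3.3.** *Let $P_k\in X$ and $r_k\to0$. A subsequence of $T_k=T_{P_k,r_k}$ converges to a minimizing legendrian cycle $T_\infty$ in $\mathbb H$. The associated varifolds converge, and the supports converge locally in the Hausdorff sense. If $Q_k\in X$ converge to $Q$ in the rescaled charts, then $\Theta(Q_k,r_kr)\to\Theta_{T_\infty}(Q,r)$ for each $r>0$.*

*Proof.* By Proposition 3.2 a subsequence converges to a locally rectifiable cycle $T_\infty$. The mass of $T_k$ for the metric $|dz|^2+\Lambda\alpha^2$ does not depend on $\Lambda$. Letting $\Lambda\to\infty$ and using lower semicontinuity, we see that $T_\infty$ is legendrian.

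Let $S$ be a compactly supported legendrian cycle. For almost every large $R$, and along a subsequence, the cycles $Z_k=\partial((T_k-T_\infty)\llcorner B_R)$ have bounded mass and tend to zero. Let $S_k$ be given by Lemma 2.3(b). Adding the cycle $(T_\infty-T_k)\llcorner B_R+S_k+S$ to $T_k$, we find
$$\|T_k\|(B_R)\le\|T_\infty+S\|(B_R)+o(1).$$
Hence $T_\infty$ is minimizing. Taking $S=0$ shows that $\|T_k\|\to\|T_\infty\|$.

Let $V$ be a limit of the varifolds. For every smooth metric, the area of $V$ in $B_R$ is at least that of $T_\infty$, with equality for the standard metric. Differentiating with respect to the metric, we find that at almost every point the $V$-average of the orthogonal projections onto the planes equals the projection onto the tangent plane of $T_\infty$. All these projections have the same norm, so $V$ is the varifold of $T_\infty$.

The supports converge by Lemma 3.1. The last assertion follows from the convergence of the varifolds and of the transition maps. □

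**Proposition 3.4.** *Let $C$ be a minimizing legendrian cycle in $\mathbb H$ for which $\Theta(0,r)$ is constant. Then $C$ is the cone over a horizontal 1-cycle $\Gamma$ in the unit sphere of $\mathbb C^2\times\{0\}$.*

*Proof.* By (3.3), $\nabla\theta=0$ almost everywhere. Hence for almost every $c>0$ the boundary of $C\llcorner\{\theta>c\}$ is supported at the origin, and so vanishes. This part of $C$ is itself minimizing, since its mass and that of the remainder add up. Applying (3.1) to it with $h=\chi_r$ gives
$$\int_{\{\theta>c\}}\psi_re^{-t}\sin\theta\,d\mu=0$$
for all $r$. Thus $\theta\le0$ almost everywhere, and in the same way $\theta\ge0$.

So $\varphi=0$ on $C$, and $(Jz)^\top=\nabla\varphi=0$. The tangent planes are lagrangian, so they contain $z$. The homotopy formula now shows that $C$ is invariant under dilations. □

In particular every limit of $T_{P,r_k}$ with $P\in X$ fixed is a nonzero minimizing cone of density $\Theta(P)$. We call it a *tangent cone* at $P$.

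## 4. Two Dimensional Minimizing Legendrian Cones

We first relate minimizing cycles to minimizing maps. A map $u\in W^{1,2}(D,M)$ defines a rectifiable chain $u_\#D$ by integration of forms, reduced mod 2 if $G=\mathbb Z_2$. Let $\nu_u$ be the image under $u$ of its area measure. Then $\|u_\#D\|\le\nu_u$, with equality if $u$ is injective. We have $u^*d\beta=d(u^*\beta)$ weakly for smooth 1-forms $\beta$. So the chains of two maps which agree near $\partial D$ differ by a cycle.

A *sheet* of a legendrian cycle $S$ is a nonconstant, continuous, weakly conformal map $u\in W^{1,2}(D,M)$ such that $u^*\alpha=0$ and
$$\|S\|=\|S-u_\#D\|+\nu_u .$$
By the triangle inequality, this identity passes to subdiscs. The map $\pi\circ u$ is weakly lagrangian.

**Lemma 4.1.** *A weakly lagrangian map $v\in W^{1,2}(D,N)$ has a lift $\tilde v\in W^{1,2}(D,M)$ with $\tilde v^*\alpha=0$. On a connected open set, two such lifts differ by a constant rotation.*

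*Proof.* By [SU] there are smooth maps $v_k:\bar D\to N$ converging to $v$ in $W^{1,2}$. Solve $d{*db_k}=-2v_k^*\omega$ with $b_k=0$ on $\partial D$. The right side tends to zero in $L^1$, so $b_k\to0$ in $W^{1,3/2}$. Since $D$ is contractible, $v_k$ has a lift with $\tilde v_k^*\alpha=*db_k$. A subsequence converges weakly in $W^{1,3/2}$ and almost everywhere to a lift $\tilde v$ with $\tilde v^*\alpha=0$. Then $|\nabla\tilde v|=|\nabla v|\in L^2$. The difference of two lifts is a circle valued Sobolev map with zero derivative. □

**Proposition 4.2.** *Let $S$ be a legendrian cycle which is minimizing in an open subset of a prequantization, and let $u$ be a sheet of $S$ in that set. Then $\pi\circ u$ is locally minimizing.*

*Proof.* Work in the chart at $u(\tau_0)$, and choose $a$ so that $S$ is minimizing in $B_{3a}$. Let $D'$ be a disc about $\tau_0$ with $u(D')\subset B_{a/2}$ and $A(u|_{D'})\le\delta$, where $\delta$ is small. Let $v:D'\to N$ be weakly lagrangian, equal to $\pi\circ u$ near $\partial D'$, with $A(v)\le\delta$. It suffices to show that $A(v)\ge A(u|_{D'})$.

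Lift $v$ so that $\tilde v=u$ near $\partial D'$. Put $R=\tilde v_\#D'$ and $w(r)=\|R\|(M\setminus B_r)$. For almost every $r\in(a/2,a)$ the slice of $R$ by $\partial B_r$ has a legendrian filling of mass at most $C_1w'(r)^2$. For some such $r$ we have $C_1w'(r)^2\le w(r)$, since otherwise integration would give $w(a/2)\ge ca^2>\delta$. This slice has mass $O(\sqrt\delta)$, so its filling lies in $B_{2a}$.

Replacing the part of $R$ outside $B_r$ by the filling gives a chain $R'$ in $B_{2a}$ with the same boundary as $u_\#D'$ and with $\mathbf M(R')\le A(v)$. Therefore
$$\|S\|(B_{2a})\le\|S-u_\#D'+R'\|(B_{2a})\le\|S\|(B_{2a})-A(u|_{D'})+A(v).\qquad□$$

**Proposition 4.3.** *A minimizing legendrian cone $C$ in $\mathbb C^2\times\{0\}$ is a finite sum of planes and unitary images of cones $C_{p,p+1}$, with pairwise disjoint links. The nonflat cones have multiplicity one. If $G=\mathbb Z_2$, so do the planes.*

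*Proof.* Decompose the link $\Gamma$ by Lemma 2.1. Let $\gamma$ be one of the loops, parametrized by arclength, and let $L$ be its length. Then
$$u(re^{i\vartheta})=r^{L/2\pi}\gamma(L\vartheta/2\pi)$$
is a sheet of $C$. A neighborhood of the origin in $\mathbb H$ is a chart of a prequantization of a flat torus, so Proposition 4.2 and Theorem 2.5 apply to $u$ near $0$. Since $u$ is homogeneous, it is its own tangent map up to scale. Hence $\gamma$ is the link of a cone $C_{p,p+1}$ traversed once, or a great circle traversed $n$ times. In particular $L\ge2\pi$, and there are finitely many loops.

If two loops meet, join them into one loop at a common point. The lengths still add up to $\mathbf M(\Gamma)$, so the same description applies to the new loop. We may therefore assume that the loops are disjoint. For $G=\mathbb Z_2$, a circle traversed $n\ge2$ times has mass less than its length, which is impossible. □

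It follows that at each $P\in X$ either $\Theta(P)\ge\sqrt2$, or $\Theta(P)=1$ and every tangent cone is a plane of multiplicity one.

**Proposition 4.4.** *For $G=\mathbb Z_2$ the density of a minimizing legendrian cone is bounded by an absolute constant. In particular only finitely many of the cones $C_{p,p+1}$ are minimizing.*

*Proof.* Let $L=\mathbf M(\Gamma)$. Fix a small $\delta>0$ and a finite $\delta$-net, for the distance $d$, in the unit sphere of $\mathbb C^2\times\{0\}$. Join each pair of net points at distance at most $3\delta$ by a shortest horizontal curve. This gives a finite graph.

Cut the loops of $\Gamma$ into arcs of length between $\delta/2$ and $\delta$, and join each endpoint to a nearest net point. Each arc, with its two joining curves and at most one edge of the graph, forms a loop of length at most $6\delta$. By Proposition 2.2, $\Gamma$ differs from a cycle in the graph by the boundary of a legendrian chain of mass at most $C\delta L$.

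The graph carries only finitely many cycles mod 2, so each of them has a legendrian filling of mass at most $C(\delta)$. The cone has mass $L/2$ in the unit ball. Thus $L/2\le C\delta L+C(\delta)$, and we choose $\delta$ with $C\delta\le1/4$. □

## 5. Regularity for the Two Dimensional Homology Problem

We return to the cycle $T$ and its support $X$.

**Lemma 5.1.** *Let $P_k\in X$, $s_k\to0$ and $r_k/s_k\to0$, and suppose $\limsup\Theta(P_k,s_k)\le1$. Then $\Theta(P_k)=1$ for large $k$, and every limit of $T_{P_k,r_k}$ is a plane of multiplicity one.*

*Proof.* For each $r>0$, Proposition 3.2 gives
$$1\le\Theta(P_k)\le\Theta(P_k,r_kr)+o(1)\le1+o(1).$$
So $\Theta(P_k)<\sqrt2$ for large $k$, and any limit has $\Theta(0,r)\equiv1$. Now apply Propositions 3.4 and 4.3. □

**Lemma 5.2.** *Let $u$ be a sheet of $T$, and let $Uu_{p,q}(\lambda\tau^n)$ be a tangent map of $\pi\circ u$ at $0$. Then some tangent cone of $T$ at $u(0)$ contains $UC_{p,q}$ with multiplicity at least $n$.*

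*Proof.* Rescale the inequality $\nu_u\le\|T\|$ along the sequence which defines the tangent map. The rescaled maps converge locally uniformly, and their area densities converge in $L^1_{loc}$. The rescaled measures $\|T\|$ subconverge by Proposition 3.3. Pass to the limit. □

The main step is the following.

**Proposition 5.3.** *If $\Theta(P)=1$, then near $P$ the cycle $T$ is a smooth embedded legendrian surface of multiplicity one, and its projection is hamiltonian stationary.*

*Proof.* Let $P_k\to P$ in $X$ and $r_k\to0$. Choose $s_k\to0$ with $r_k+d(P,P_k)=o(s_k)$. Proposition 3.3, applied to $T_{P,s_k}$, shows that $\Theta(P_k,s_k)\to1$. By Lemma 5.1, the density is 1 near $P$ and every limit of $T_{P_k,r_k}$ is a plane of multiplicity one.

The supports converge in the Hausdorff sense, and on a lagrangian plane through the origin $d$ is the euclidean distance. Hence the compact space $(X,d)$ satisfies the hypothesis of Theorem 2.6(a) at $P$. Let $Y\subset X$ be a neighborhood of $P$ homeomorphic to $\mathbb R^2$.

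By Lemma 3.1 and Proposition 3.2, the measures $\|T\|$ and $\mathcal H^2_d$ are comparable on $X$. The Riemannian measure $\mathcal H^2$ is at most $\mathcal H^2_d$. Hence $\|T\|=m\,\mathcal H^2\llcorner X$ with an integer multiplicity $m\ge1$.

Let $h:\Omega\to Y$ be given by Theorem 2.6(b). On almost every line, $h$ is absolutely continuous for $d$, with speed at most $g_h$. Thus $h\in W^{1,2}_{loc}(\Omega,M)$, $h^*\alpha=0$ and $|\nabla h|\le2g_h$. Up to a null set, $\Omega$ is a countable union of compact sets on which $h$ is Lipschitz. For a Borel subset $E$ of one of these, the area formula gives
$$\int_E|\nabla h|^2\le C\|T\|(h(E))=C\int_E(m\circ h)\,|\partial_1h\wedge\partial_2h| .$$
Consequently
$$|\nabla h|^2\le C\,(m\circ h)\,|\partial_1h\wedge\partial_2h|\quad\text{almost everywhere.}\tag{5.1}$$

Suppose $G=\mathbb Z_2$. Then $m=1$, so the metric induced by $h$ has bounded distortion where it is nonzero. By the measurable Riemann mapping theorem, a quasiconformal change of variables turns $h$, near $h^{-1}(P)$, into a weakly conformal map $u\in W^{1,2}(D,M)$ with $u(0)=P$. This map is injective and takes values in $X$, and $\|T\|=\mathcal H^2\llcorner X$. So $u$ is a sheet of $T$.

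Suppose $G=\mathbb Z$. We claim that near $P$ we have $T=\pm S$, where $S=h_\#\Omega$. Near $P$ the chain $S$ is an integral cycle, and $S=T\llcorner f$ with $|f|\le1$. It is nonzero in every neighborhood of $P$ by (5.1). Along any sequence of rescalings for which $T$ converges to a plane of multiplicity one, the constancy theorem shows that $S$ subconverges to $e$ times that plane, with $e\in\{0,\pm1\}$. The masses of $T$ converge, so its orienting 2-vectors converge in mean, and $f$ converges weakly to $e$.

Now consider the average of $f$ with respect to $(r-d(Q,\cdot))^+\|T\|$. It depends continuously on $(Q,r)$. It is within $1/3$ of $\{0,\pm1\}$ when $Q\in Y$ is near $P$ and $r$ is small. By connectedness it stays near a single value $e$, and for each such $Q$ it tends to $e$ as $r\to0$. The measure $\|T\|$ is doubling, so Lebesgue's theorem gives $f=e$ almost everywhere near $P$. This proves the claim. Thus $m=1$ near $P$, and with the appropriate orientation we obtain a sheet $u$ as before.

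In either case Proposition 4.2 and Theorem 2.5 apply to $\pi\circ u$. By Lemma 5.2, its tangent map at $0$ has $p=q=n=1$. Hence $u$ is a smooth immersion near $0$. It is also a homeomorphism onto a neighborhood of $P$ in $X$. □

**Proposition 5.4.** *Suppose that $T_k=T_{P,r_k}$ converges to a cone $C$ of multiplicity one. Then the convergence is smooth on compact subsets of $\mathbb H\setminus\{0\}$.*

*Proof.* By Proposition 4.3, $C$ is smooth and has density 1 away from the origin. Let $Q_k\in X$ converge in the rescaled charts to a point $Q\ne0$. By Proposition 3.3, $\Theta(Q_k,r_ks_k)\to1$ whenever $s_k\to0$ slowly enough. Lemma 5.1 then shows that $\Theta(Q_k)=1$ for large $k$, and that all limits of $T_{Q_k,r_k\sigma_k}$ with $\sigma_k\to0$ are planes. In particular, by Proposition 5.3, $T_k$ is smooth on any fixed compact annulus $K$ for large $k$.

Let $\mathrm{II}_k$ be the second fundamental form of the projection of $T_k$. Where $|\mathrm{II}_k|$ is bounded, the projection is locally a graph $y=\nabla f_k(x)$ over a disc of fixed radius, with $f_k$ small in $C^2$ and bounded in $C^3$. Such graphs are hamiltonian stationary, so the Schauder estimates in the proof of [SW, Proposition 4.6] bound all higher derivatives of $f_k$ on smaller discs.

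Suppose that the maximum of $|\mathrm{II}_k|\,d(\cdot,\partial K)$ over $K\cap\operatorname{spt}T_k$ is unbounded. Rescale about a maximum point so that $|\mathrm{II}_k|=1$ there. Then $|\mathrm{II}_k|\le2$ on larger and larger balls. The graphs through the maximum points subconverge smoothly to a surface with $|\mathrm{II}|=1$ at the origin. But this surface lies in a plane, by the first paragraph. This contradiction shows that $|\mathrm{II}_k|$ is locally bounded in the interior of $K$.

Thus $T_k$ is locally a union of disjoint pieces converging smoothly to $C$. There is only one piece, because the masses converge. □

Let $F\subset X$ be the set of points at which some tangent cone contains a plane of multiplicity at least two. By Proposition 4.3, $F$ is empty if $G=\mathbb Z_2$.

**Theorem 5.5.** *Let $P\in X\setminus F$. Near $P$ the cycle $T$ is the sum of finitely many injective sheets $u_i$, which meet only at $u_i(0)=P$. Each $\pi\circ u_i$ is Lipschitz, and is a smooth hamiltonian stationary immersion away from $0$. At $0$ it is either a smooth immersion, or has a tangent cone $C_{p,p+1}$ of multiplicity one, up to a unitary map.*

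*Proof.* Every sequence $r_k\to0$ has a subsequence to which Proposition 5.4 applies. Hence there is $r_1>0$ such that $X\cap\bar B_{r_1}\setminus\{P\}$ is a smooth surface of multiplicity one on which $|\nabla\rho|\ge1/2$. The function $\rho$ is proper on this surface, so the surface is a product of $(0,r_1]$ with finitely many circles.

Let $E$ be one of these annuli. By the mass bound, logarithmic cutoff functions of $\rho$ about $P$ have arbitrarily small Dirichlet integral on $E$. So the interior of $E$ is conformally a punctured disc. A conformal parametrization $u:D\setminus\{0\}\to E$ has finite energy and extends continuously by $u(0)=P$. With the appropriate orientation it is a sheet of $T$.

Now apply Proposition 4.2 and Theorem 2.5. Lemma 5.2 shows that the tangent map at $0$ has $n=1$. □

## 6. Existence

**Proposition 6.1.** *A class $\mathfrak a\in H_2(N;G)$ has a minimizer if $G=\mathbb Z_2$ and the Euler class of $M$ is even, or if $G=\mathbb Z$ and $[\omega](\mathfrak a)=0$. Every minimizer is minimizing in each chart.*

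*Proof.* In both cases the Euler class annihilates $\mathfrak a$. By the Gysin sequence, $\mathfrak a$ is the projection of a class in $H_2(M;G)$. Represent this class by a continuous map of a closed surface, oriented if $G=\mathbb Z$, and triangulate the surface finely. Replace each edge by a shortest horizontal curve. The boundary of each triangle becomes a short horizontal loop, which we fill in a chart by Proposition 2.2. The new map is horizontal, Lipschitz, and uniformly close to the original one. So there are legendrian cycles with $\pi_*[T]=\mathfrak a$.

A minimizing sequence subconverges to a rectifiable cycle. The homology class is preserved in the limit, and the mass is lower semicontinuous. The limit is legendrian by the first paragraph of the proof of Proposition 3.3. The last assertion holds because the charts are contractible. □

For $G=\mathbb Z$, existence was proved in [O].

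## 7. Main Results

**Theorem 7.1.** *Let $(N,\omega)$ be a compact connected symplectic 4-manifold with compatible metric and rational symplectic form, and let $M$ be a prequantization with even Euler class. Every nonzero class $\mathfrak a\in H_2(N;\mathbb Z_2)$ has a minimizer. Every minimizer is the lift of a quantized lagrangian Lipschitz map $\ell:\Sigma\to N$ representing $\mathfrak a$, where $\Sigma$ is a closed surface, possibly disconnected or nonorientable. Moreover:*

1. *The area of $\ell$ is at most that of any quantized map of any closed surface in the class $\mathfrak a$.*
2. *The map $\ell$ is a smooth immersion off a finite set of singular points, and has no branch points. Its lift is injective off a finite set.*
3. *At each singular point $\ell$ has a tangent cone $C_{p,p+1}$ of multiplicity one, where $p$ is bounded by an absolute constant. The local Maslov index is $1$ or $-1$.*
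4. *The number of singular points is congruent to $\chi(\Sigma)+c_1(N)(\mathfrak a)$ mod 2.*
5. *Away from the singular points $\ell$ is hamiltonian stationary, so its mean curvature satisfies the Hodge-type system of [SW].*

*Proof.* Existence is Proposition 6.1. Let $T$ be a minimizer. Since $F$ is empty and $X$ is compact, Theorem 5.5 shows that $X$ is smooth off a finite set, and that the smooth part has finitely many ends, each a punctured disc. Let $\Sigma$ be obtained by adding one point to each end, and let $\ell$ be the projection to $N$. The lift of $\ell$ defines the cycle $T$, and $A(\ell)=\mathbf M(T)$. This gives (1), (2) and (5). Assertion (3) follows from Theorem 5.5, Lemma 5.2 and Proposition 4.4.

For (4), let $\mathfrak o$ be the orientation line bundle of $\Sigma$. Where $\ell$ is an immersion we have $\ell^*TN=T\Sigma\otimes\mathbb C$, so the complex line bundle $\ell^*(\det TN)\otimes\mathfrak o$ has a canonical unit section there. By Proposition 5.4 this section has index $\pm1$ at each singular point. The mod 2 Euler number of the bundle is $c_1(N)(\mathfrak a)+w_1(\Sigma)^2[\Sigma]$, and $w_1(\Sigma)^2[\Sigma]\equiv\chi(\Sigma)$. □

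**Theorem 7.2.** *Let $N$ be as above and let $M$ be any prequantization. Every lagrangian class $\mathfrak a\in H_2(N;\mathbb Z)$ has a minimizer $T$. For every minimizer the set $F$ is closed and is contained in $\{\Theta\ge2\}$. Off $F$ the singular set of $T$ is discrete, and $T$ has the structure described in Theorem 5.5. If $F$ is empty, $T$ is the lift of a closed oriented lagrangian surface which is immersed except at finitely many conical points of Maslov index $\pm1$.*

*Proof.* Combine Proposition 6.1 and Theorem 5.5. A point of $X\setminus F$ has a punctured neighborhood in which $T$ is smooth with multiplicity one, so $F$ is closed. □

We do not know whether an integral minimizer has finite topological type near $F$. Nor do we know which nonflat cones, if any, actually occur in Theorem 7.1. The nonorientable comparison surfaces of [SW, Proposition 7.8], which rest on the work of Qiu [Q], do not decide this, because their periods are not quantized. They do show that the condition on periods cannot simply be dropped.

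**Proposition 7.3.** *Let $N$ be a K3 surface with a Ricci-flat Kähler metric whose Kähler class is integral and primitive. Let $\mathfrak a\in H_2(N;\mathbb Z_2)$ satisfy $[\omega](\mathfrak a)\equiv1$ mod 2. No weakly conformal lagrangian map of a closed surface has least area among all continuous $W^{1,2}$ lagrangian maps of closed surfaces in the class $\mathfrak a$.*

*Proof.* Suppose that $\ell:\Sigma\to N$ is such a map, and discard the components on which it is constant. Then Theorem 2.5 applies.

Suppose some tangent map is nonflat. Then suitable small discs, after rescaling, converge in area to a truncated nonflat cone, and their boundaries converge uniformly with bounded length. By [SW, Proposition 7.8] the boundary of this cone spans a nonorientable lagrangian surface of smaller area. By [SW, Lemma 7.7] this surface can be joined to the boundaries of the discs by lagrangian surfaces whose areas tend to zero. The replacement takes place in a Darboux ball and lowers the area of $\ell$, a contradiction.

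So $\ell$ is a lagrangian stationary branched immersion. By [SW, Lemma 8.2], whose proof does not use an orientation, it is minimal. The lagrangian angle is then locally constant. On each component the real part of a constant multiple of the holomorphic volume form is therefore nonzero off the branch points, and so $\Sigma$ is orientable. Thus $\mathfrak a$ is the reduction of an integral class annihilated by $[\omega]$, contrary to hypothesis. □
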